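\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\W{\mathcal W}
\def\F{\mathcal F}
\def\Var{\operatorname{Var}}

\title{Conformal type and the Willmore inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a torus of modulus $a+ib$ immersed in $S^n$ has Willmore energy at least $\pi^2(b+1/b)$ whenever $b\le\sqrt3$, with equality only for a product of two circles. Hence the product tori minimize the energy in their conformal classes, in every codimension, throughout the range in which they are stable. For $b>\sqrt3$ we prove that the energy exceeds $4\pi^2/\sqrt3$, and we give an explicit lower bound that tends to $8\pi$ exponentially fast.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

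The Willmore energy of an immersion $F$ of a closed surface into the unit sphere $S^n$, $n\ge 3$, is
$$\W(F)=\int (1+|H|^2)\,dA,$$
where $H$ is the mean curvature vector, that is, half the trace of the second fundamental form. It is unchanged by conformal transformations of $S^n$. Marques and Neves \cite{MN} proved Willmore's conjecture by showing that $\W\ge2\pi^2$ for embedded surfaces of positive genus in $S^3$, with equality only for conformal images of the Clifford torus. Very recently Ni and Wang \cite{NW} proved the same statement for tori in every $S^n$.

The constant $2\pi^2$ is attained only in the conformal class of the square torus. The purpose of this paper is to replace it by a larger constant that depends on the conformal class, and that is optimal for an explicit interval of classes.

\subsection{Definition}
Every Riemannian torus is conformally equivalent to some
$$T_{a,b}=\R^2/\big(2\pi\Z(1,0)+2\pi\Z(a,b)\big),\qquad |a|\le \tfrac12,\quad b>0,\quad a^2+b^2\ge1.$$
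We call $a+ib$ its {\bf modulus}. For $b\ge1$, the {\bf product torus} is the conformal embedding
$$F_b:T_{0,b}\to S^3\subset S^n,\qquad F_b(x,y)=\frac{(e^{ix},\,b\,e^{iy/b})}{\sqrt{1+b^2}}.$$
Its energy is $\pi^2(b+1/b)$, and $F_1$ is the Clifford torus.

\medskip

All immersions below are smooth. Our main result is:

\subsection*{Theorem A}
\textit{Let $F:T_{a,b}\to S^n$ be a conformal immersion with $b\le\sqrt3$. Then
$$\W(F)\ge\pi^2\Big(b+\frac1b\Big).$$
Equality holds if and only if $a=0$ and $F=F_b$ up to a conformal transformation of $S^n$.}

\medskip

The number $\sqrt3$ cannot be increased. Indeed, Kuwert and Lorenz \cite{KLo} showed that $F_b$ is a stable critical point of $\W$ in its conformal class in $S^3$ exactly when $b\le\sqrt3$.

The problem of minimizing $\W$ in a conformal class goes back to Li and Yau \cite{LY}. Their conformal area gives $\W\ge2\pi^2/b$ for $b\le1$, which settles the square class. They also obtained the bound of Theorem A for rectangular tori whose induced metric is flat. Montiel and Ros \cite{MR} enlarged the set of classes where conformal area gives $2\pi^2$, but on rectangular classes with $b>1$ the conformal area is less than $2\pi^2$ (see the discussion in \cite{NW}). Kuwert and Sch\"atzle \cite{KS} proved that a smooth minimizer exists in each class whose infimum is below $8\pi$.

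The closest earlier results on minimizers are those of Ndiaye and Sch\"atzle \cite{NS1,NS2}. Starting from the theorem of Marques and Neves, they proved that $F_b$ is a minimizer when $b$ is sufficiently close to $1$. Heller and Ndiaye \cite{HN} treated certain non-rectangular classes near the square one. It has been conjectured that the minimizers in rectangular classes are the product tori for $b\le\sqrt3$ and the two-lobed Delaunay tori for $b>\sqrt3$ (see Heller and Pedit \cite{HP}). Theorem A proves the first of these two assertions, in all codimensions.

The next two theorems concern the remaining conformal classes.

\subsection*{Theorem B}
\textit{Let $F:T_{a,b}\to S^n$ be a conformal immersion with $b>\sqrt3$. Then}
$$\W(F)>\frac{4\pi^2}{\sqrt3}=\W(F_{\sqrt3}).$$

Let $\mathsf K(k)$ and $\mathsf E(k)$ be the complete elliptic integrals of the first and second kind.

\subsection*{Theorem C}
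\textit{Let $F:T_{a,b}\to S^n$ be a conformal immersion with $b>2$, and define $k\in(0,1)$ by $\mathsf K(k)=\pi b/4$. Then}
$$\W(F)\ge4\pi\big(2\mathsf E(k)-(1-k^2)\mathsf K(k)\big).$$

The right-hand side equals $8\pi-(32\pi+o(1))e^{-\pi b/2}$ as $b\to\infty$. The fact that $\liminf\W\ge8\pi$ when the conformal class degenerates was known from compactness arguments \cite{KLi,R}.

Theorems A and B together give the following corollary.

\subsection*{Corollary D}
\textit{Every immersed torus in $S^n$ of modulus $a+ib$ satisfies
$$\W\ge\pi^2\min\Big\{b+\frac1b,\ \frac4{\sqrt3}\Big\},$$
and the product tori $F_b$ with $1\le b\le\sqrt3$ are the only cases of equality, up to conformal transformations.}

\medskip

Since $b+1/b\ge2$, Corollary D contains the genus one case of \cite{MN} and the theorem of \cite{NW}. Our proof uses neither result.

\subsection{Remark}
We do not determine the minimizers when $b>\sqrt3$ or $a\ne0$, and we do not claim that the rate in Theorem C is optimal. For surfaces of genus at least two we add nothing to \cite{MN}.

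\section{Main ideas and organization}

\subsection{Moving normalization}
Li and Yau bound $\W(F)$ from below by the area of a single conformal image of $F$. This loses energy on $F_b$ for $b>1$, because no conformal image of $F_b$ is minimal. We let the conformal transformation depend on the circle $\{y=\mathrm{const}\}$. It is then described by a closed curve $v(y)$ in the unit ball. Completing a square in the first variation formula, as in Simon's monotonicity identity \cite{S}, gives a lower bound for $\W$ that contains only first derivatives of $F$.

\subsection{Centre curves}
We choose $v=\theta U$, where $\theta$ is a constant and $U(y)$ is a centre of mass of the circle $F(\cdot,y)$, with a weight determined by $v(y)$ itself. The outcome is an inequality
$$\W(F)\ge2\pi\int_0^{2\pi b}L_\theta(U,U')\,dy$$
with an explicit Lagrangian $L_\theta$. It is an equality for $F_b$ when $\theta=1-1/b^2$.

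The idea of reducing the Willmore inequality to the curve of centres of these circles, together with their radii, is due to Ni and Wang \cite{NW}. Their curve is the unweighted one, corresponding to $\theta=0$, and they estimate it through the Gauss map. The use of conformality to bound the area by either the $x$-derivative or the $y$-derivative comes from Montiel and Ros \cite{MR}. Our construction of $U$ is a variant of the conformal barycenter of Douady and Earle \cite{DE}.

\subsection{Halving}
Instead of Hersch's condition $\int F=0$, we normalize $F$ so that $U(y_0+\pi b)=-U(y_0)$. As in Steiner's halving argument for the isoperimetric problem, the two halves of $U$ can then be estimated separately. On each half $|U|$ has equal end values, so it behaves like a function of period $\pi b$. This doubling of the lowest frequency is what allows us to reach $\sqrt3$.

\subsection{Large $b$}
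For Theorems B and C we choose $\theta$ and $y_0$ by a degree argument. Theorem B is reduced to the case $b=\sqrt3$ by contracting the curve $U$ in a way that does not increase its action. Theorem C is reduced to an inequality for the pendulum.

\subsection{Organization}
Part I contains the main argument. The energy estimate is proved in Section \ref{centre}, the inequality for the halves of $U$ in Section \ref{arcs}, and Theorems A, B and C in Sections \ref{proofA}, \ref{proofB} and \ref{proofC}. Four auxiliary results are stated where they are needed and proved in Part II.

\part*{Part I. Proof of the main theorems}

\section{Centre curves: Energy estimate}\label{centre}

\subsection{Notation}
Let $F:T_{a,b}\to S^n\subset\R^{n+1}$ be a conformal immersion. Thus
$$|F_x|=|F_y|=e^\omega,\qquad F_x\cdot F_y=0,\qquad F_{xx}+F_{yy}=2e^{2\omega}(H-F).$$
For a function $h$ on the torus we write $\E h(y)=\frac1{2\pi}\int_0^{2\pi}h(x,y)\,dx$. This function has period $2\pi b$, whatever the value of $a$. A prime denotes $d/dy$, and $\mathbb B$ is the open unit ball of $\R^{n+1}$.

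Given $\theta\in(0,1]$ and a $C^1$ curve $U$ in $\mathbb B$, we set
$$r=\sqrt{1-|U|^2},\qquad \sigma=\sqrt{|U'|^2+r'^2},\qquad D=1-\theta|U|^2=1-\theta+\theta r^2,$$
and
$$L_\theta=\frac{1-\theta}{D^2}\Big(\theta r'^2+\max\{r^2,\sigma^2\}\Big).$$

\subsection{Definition}
A {\bf $\theta$-centre curve} of $F$ is a smooth curve $U:\R\to\mathbb B$ of period $2\pi b$ such that
$$U=\frac{\E(F/\ell)}{\E(1/\ell)},\qquad\text{where}\quad \ell(x,y)=1-\theta\,U(y)\cdot F(x,y).$$

\subsection{Theorem}\label{existence}
\textit{For every $\theta\in(0,1]$ and $y_0\in\R$ there are a conformal transformation $\varphi$ of $S^n$ and a $\theta$-centre curve $U=U_{\theta,y_0}$ of $\varphi\circ F$ such that
$$U(y_0+\pi b)=-U(y_0).$$
They can be chosen so that $U_{\theta,y_0+\pi b}=U_{\theta,y_0}$ and so that $U(y)$ and $U'(y)$ are continuous functions of $(\theta,y_0,y)$.}

\medskip

This is proved in Section \ref{construction}. The link with the Willmore energy is the next theorem.

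\subsection{Theorem}\label{energy}
\textit{If $0<\theta<1$ and $U$ is a $\theta$-centre curve of $F$, then}
$$\W(F)\ge2\pi\int_0^{2\pi b}\Big(L_\theta+\frac\theta D\big(\max\{r^2,\sigma^2\}-\sigma^2\big)\Big)dy\ \ge\ 2\pi\int_0^{2\pi b}L_\theta\,dy.$$

\begin{proof}
Put $v=\theta U$ and $\kappa=1-|v|^2$, so that $\ell=1-v\cdot F>0$. Let $v^\perp$ be the component of $v$ orthogonal to $F$, $F_x$ and $F_y$, and let $\nu=v^\perp/\ell$. The vector field $\xi=(v-(v\cdot F)F)/\ell$ is defined on the torus, and integration by parts gives
$$\int\big(F_x\cdot\xi_x+F_y\cdot\xi_y+2e^{2\omega}H\cdot\nu\big)\,dx\,dy=0.$$
Since $(v\cdot F_x)^2+(v\cdot F_y)^2=e^{2\omega}(|v|^2-(v\cdot F)^2-|v^\perp|^2)$, we have
$$F_x\cdot\xi_x+F_y\cdot\xi_y=e^{2\omega}\Big(1-\frac\kappa{\ell^2}-|\nu|^2\Big)+M,\qquad
M=\frac{v'\cdot F_y}\ell+\frac{(v\cdot F_y)(v'\cdot F)}{\ell^2}.$$
Therefore
$$\W(F)=\int\Big(e^{2\omega}|H-\nu|^2+\frac{\kappa e^{2\omega}}{\ell^2}-M\Big)dx\,dy.$$
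Define
$$Y=\E(F/\ell),\qquad A=\E(e^{2\omega}/\ell^2),\qquad V=\E\big((v'\cdot F/\ell)^2\big)-(v'\cdot Y)^2\ge0.$$
Differentiating $Y$ we find $v'\cdot Y'=\E M+\E\big((v'\cdot F/\ell)^2\big)$. Hence
\begin{equation}\label{first}
\W(F)\ge2\pi\int_0^{2\pi b}\big(\kappa A+V-v'\cdot Y'+(v'\cdot Y)^2\big)\,dy.
\end{equation}

To estimate $\kappa A+V$ we use the Lorentz product $\langle(s,p),(t,w)\rangle=-st+p\cdot w$ on $\R\times\R^{n+1}$. Let
$$P=(1,v),\qquad N=(1,F)/\ell,\qquad \overline N=\E N,\qquad \widetilde N=N-\overline N.$$
Then $\langle P,P\rangle=-\kappa$ and $\langle P,N\rangle=-1$. Because $N$ is null,
$$\langle N_x,N_x\rangle=\langle N_y,N_y\rangle=e^{2\omega}/\ell^2.$$
The vector $\overline N$ is a multiple of $(1,U)$ and $\langle P,\overline N\rangle=-1$, so $\overline N=(1,U)/D$. In particular $Y=U/D$. For fixed $y$, the function $\widetilde N$ takes values in the Euclidean space $P(y)^\perp$, and
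$$\E|\widetilde N|^2=-\langle\overline N,\overline N\rangle=R^2,\qquad\text{where}\quad R=r/D.$$
Wirtinger's inequality in $x$ gives
\begin{equation}\label{xbound}
A=\E|\widetilde N_x|^2\ge R^2.
\end{equation}

Let $\widetilde N_y^\perp$ be the projection of $\widetilde N_y$ onto $P^\perp$. From $\langle\widetilde N_y,P\rangle=-\langle\widetilde N,P'\rangle$ and $\E\langle\widetilde N,P'\rangle^2=V$ we obtain
\begin{equation}\label{ybound}
\kappa A+V=\kappa\big(\langle\overline N',\overline N'\rangle+\E|\widetilde N_y^\perp|^2\big).
\end{equation}
Now $RR'=\E\langle\widetilde N,\widetilde N_y^\perp\rangle$, and so $\E|\widetilde N_y^\perp|^2\ge R'^2$. Moreover
\begin{equation}\label{null}
\langle\overline N',\overline N'\rangle+R'^2=\sigma^2/D^2,
\end{equation}
because $(1,U,r)$ is a null vector of $\R\times\R^{n+2}$. Together with \eqref{xbound} this proves
\begin{equation}\label{both}
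\kappa A+V\ge\frac\kappa{D^2}\max\{r^2,\sigma^2\}.
\end{equation}

Finally, $v=\theta U$, $Y=U/D$ and $U\cdot U'=-rr'$ give
$$-v'\cdot Y'+(v'\cdot Y)^2=-\frac{\theta|U'|^2}D-\frac{\theta^2r^2r'^2}{D^2}=-\frac{\theta\sigma^2}D+\frac{\theta(1-\theta)r'^2}{D^2}.$$
Insert this and \eqref{both} in \eqref{first}, and use $\kappa=1-\theta+\theta D$.
\end{proof}

\section{Centre curves: Lower bound on the action}\label{arcs}

In this section $U$ is any $C^1$ curve in $\mathbb B$ and $0<\theta<1$.

\subsection{Notation}\label{variables}
Define $q\in(0,1]$, $X$, $\mu$, $s$ and $\psi\in(0,\pi/2)$ by
$$q=\frac{r^2}D,\qquad X=\sqrt{\frac{1-\theta}D}\;U,\qquad \mu=q(1-\theta q),\qquad s=\frac\sigma r,\qquad \sin^2\psi=\theta q.$$
Then $|X|^2=1-q$ and $\cos^2\psi=1-\theta q=(1-\theta)/D$. Since $\tan\psi=r\sqrt{\theta/(1-\theta)}$, we have
$$\psi'^2=\frac{\theta(1-\theta)r'^2}{D^2}=\frac{\theta q'^2}{4q(1-\theta q)},\qquad \mu=\frac{(1-\theta)r^2}{D^2}.$$
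Therefore
\begin{equation}\label{Lform}
L_\theta=\psi'^2+\mu\max\{1,s^2\}.
\end{equation}

\subsection{Lemma}\label{twobounds}
\textit{We have}
\begin{align}
L_\theta&\ge\frac{\theta q'^2}{4q(1-\theta q)}+q(1-\theta q),\label{L0}\\
L_\theta&\ge|X'|^2+\frac{q'^2}{4q}+\theta q(1-q).\label{L1}
\end{align}

\begin{proof}
The first inequality is immediate from \eqref{Lform}. For the second, differentiate the unit vector
$$(U\cos\psi,\ r\cos\psi,\ \sin\psi)=\big(X,\ \sqrt{(1-\theta)q},\ \sqrt{\theta q}\,\big)$$
to get
$$|X'|^2+\frac{q'^2}{4q}=\psi'^2+\sigma^2\cos^2\psi=\psi'^2+D\mu s^2.$$
Since $0<D\le1$, we have $\max\{1,s^2\}\ge Ds^2+1-D$. It remains to note that $(1-D)\mu=\theta q(1-q)$.
\end{proof}

For a function $h$ on an interval of length $\pi b$ we denote its mean by $\overline h$, and we write $\Var h=\overline{h^2}-\overline h^{\,2}$. The next lemma is proved in Section \ref{elementary}.

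\subsection{Lemma}\label{variance}
\textit{Let $q$ be a positive $C^1$ function on $[0,\pi b]$ with $q(0)=q(\pi b)$, and let $\lambda\ge0$ be a constant with $\lambda q<1$. Then
$$\Var q\le b^2\,\overline q\,(1-\lambda\overline q)\;\overline{\Big(\frac{q'^2}{4q(1-\lambda q)}\Big)}.$$
If $\lambda=0$, equality holds only for constant $q$.}

\subsection{Theorem}\label{arc}
\textit{Let $1<b\le\sqrt3$ and $\theta=1-1/b^2$. If $U:[0,\pi b]\to\mathbb B$ is $C^1$ and $U(\pi b)=-U(0)$, then
$$\int_0^{\pi b}L_\theta\,dy\ge\frac\pi4\Big(b+\frac1b\Big).$$
If equality holds, then either $U\equiv0$ or
\begin{equation}\label{circle}
U(y)=\frac b{\sqrt{1+b^2}}\Big(e_1\cos\frac yb+e_2\sin\frac yb\Big)
\end{equation}
for some orthonormal vectors $e_1,e_2$. In the second case $s\equiv1$.}

\begin{proof}
We have $1/b^2=1-\theta$ and $0<\theta\le2/3$. We must show that $\overline{L_\theta}\ge c$, where $c=(2-\theta)/4$. Note that $X(\pi b)=-X(0)$ and $q(\pi b)=q(0)$.

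Suppose first that $\overline q\le1/2$, and write $\eta=1/2-\overline q\in[0,1/2)$. Wirtinger's inequality for antiperiodic functions gives
$$\overline{|X'|^2}\ge\overline{|X|^2}/b^2=(1-\theta)(1-\overline q).$$
By \eqref{L1} and Lemma \ref{variance} with $\lambda=0$,
\begin{align*}
\overline{L_\theta}&\ge(1-\theta)(1-\overline q)+\frac{1-\theta}{\overline q}\Var q+\theta\,\overline q(1-\overline q)-\theta\Var q\\
&=c+\eta(1-\theta-\theta\eta)+\Big(\frac{1-\theta}{\overline q}-\theta\Big)\Var q.
\end{align*}
Since $\theta\le2(1-\theta)$, we have $1-\theta-\theta\eta>0$ and $(1-\theta)/\overline q\ge\theta$. Hence $\overline{L_\theta}\ge c$.

If equality holds, then $\eta=0$, and equality holds both in Lemma \ref{variance} and in Wirtinger's inequality. Thus $q\equiv1/2$ and $X''=-X/b^2$, with $|X|$ constant. It follows that $r^2=1/(1+b^2)$ and that $U$ is given by \eqref{circle}. For this curve $\sigma=r$.

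Suppose now that $\overline q>1/2$. Let $m=\overline q(1-\theta\overline q)$ and $t=\theta\Var q/m$. We have $0\le t<1$, because $m-\theta\Var q=\overline\mu>0$. By \eqref{L0} and Lemma \ref{variance} with $\lambda=\theta$,
$$\overline{L_\theta}\ge\frac{\theta\Var q}{b^2m}+m-\theta\Var q=t(1-\theta)+(1-t)m.$$
The condition $\theta\le2/3$ means that $1-\theta\ge c$. As a function of $\overline q$, the quantity $m$ is strictly concave, equal to $c$ at $1/2$ and equal to $1-\theta$ at $1$. Hence $m\ge c$, with strict inequality if $\overline q<1$. So $\overline{L_\theta}\ge c$, and equality forces $q\equiv1$, that is, $U\equiv0$.
\end{proof}

\section{Proof of Theorem A}\label{proofA}

We already know that $F_b$ gives equality.

\subsection{The case $b\le1$}
We recall the argument of Li and Yau \cite{LY}. By Hersch's lemma we can apply a conformal transformation so that $\int F\,dx\,dy=0$. The eigenvalues of the flat torus $T_{a,b}$ are $j^2+(l-ja)^2/b^2$ with $j,l\in\Z$, and the least positive one is $1/b^2$. Hence
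$$\W(F)\ge\frac12\int(|F_x|^2+|F_y|^2)\,dx\,dy\ge\frac{2\pi^2}b\ge\pi^2\Big(b+\frac1b\Big).$$
If equality holds throughout, then $b=1$ and the components of $F$ are first eigenfunctions. For $a\ne0$ these do not depend on $x$, so $a=0$ and
$$F=\alpha_1\cos x+\alpha_2\sin x+\alpha_3\cos y+\alpha_4\sin y.$$
By conformality the $\alpha_i$ are orthogonal and of equal length. Thus $F$ is congruent to $F_1$.

\subsection{The case $1<b\le\sqrt3$}
Let $\theta=1-1/b^2$. By Theorem \ref{existence} and conformal invariance, we can assume that $F$ has a $\theta$-centre curve $U$ with $U(\pi b)=-U(0)$. Then also $U(2\pi b)=-U(\pi b)$. We apply Theorem \ref{energy}, and then Theorem \ref{arc} on $[0,\pi b]$ and on $[\pi b,2\pi b]$. This gives
$$\W(F)\ge2\pi\cdot2\cdot\frac\pi4\Big(b+\frac1b\Big)=\pi^2\Big(b+\frac1b\Big).$$

Suppose that equality holds. Theorem \ref{energy} shows that $\sigma\ge r>0$ everywhere, so $U$ does not vanish identically on either interval. By Theorem \ref{arc}, $U$ has the form \eqref{circle} on each of them. Since $U$ is smooth, \eqref{circle} holds on all of $\R$ with a single pair $e_1,e_2$. In particular $r$, $D$ and $R$ are constant, and $\sigma=r$.

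We use the notation of the proof of Theorem \ref{energy}. Equality must hold in \eqref{both}, so $\kappa A+V=\kappa R^2$. By \eqref{xbound} this implies $V=0$ and $A=R^2$. Then \eqref{ybound} and \eqref{null} give $\widetilde N_y^\perp=0$, while $V=0$ gives $\langle\widetilde N_y,P\rangle=0$. Hence $\widetilde N$ does not depend on $y$. Equality in \eqref{xbound} now yields
$$\widetilde N=\alpha_1\cos x+\alpha_2\sin x$$
with constant vectors $\alpha_1,\alpha_2$.

These vectors are orthogonal to $P(y)=(1,\theta U(y))$ for all $y$. Therefore they lie in $\{0\}\times\R^{n+1}$ and are orthogonal to $e_1$ and $e_2$. The first component of $N=\overline N+\widetilde N$ shows that $\ell=D$, and the remaining components give
$$F=U(y)+D(\alpha_1\cos x+\alpha_2\sin x).$$
Since $|F|=1$, the vectors $D\alpha_1$ and $D\alpha_2$ are orthogonal and have length $r=(1+b^2)^{-1/2}$. So $F$ is congruent to $F_b$. Finally, $F(x+2\pi a,y+2\pi b)=F(x,y)$ forces $a=0$. \qed

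\section{Proof of Theorem B}\label{proofB}

We need two more results from Part II. The first lets us impose the same condition on both halves of a centre curve. It is proved in Section \ref{elementary}.

\subsection{Lemma}\label{degree}
\textit{Let $g:[\theta_1,\theta_2]\times\R\to\R$ be continuous and of period $2\pi b$ in the second variable. Suppose that $g(\theta_1,\cdot)>0$ and $g(\theta_2,\cdot)<0$. Then there are $\theta\in(\theta_1,\theta_2)$ and $y_0\in\R$ such that}
$$g(\theta,y_0)=g(\theta,y_0+\pi b)=0.$$

For the second, define
$$\Phi_\theta(U)=\frac{(1-\theta)U}{1-\theta|U|^2}.$$
For $0<\theta<1$ this is an odd diffeomorphism of $\mathbb B$, and $\Phi_1=0$. In the notation of \ref{variables}, let
$$\F_\theta=\frac{\psi'^2}s+\mu s,$$
with $\F_\theta=0$ where $s=0$. The next theorem is proved in Section \ref{monotone}.

\subsection{Theorem}\label{contraction}
\textit{Let $0<\theta_0\le\theta<1$.
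\begin{itemize}
\item[(i)] Along every $C^1$ curve in $\mathbb B$ we have $\psi'^2\le\mu s^2$ and $\F_\theta\le L_\theta$.
\item[(ii)] If $U$ and $\widehat U$ are $C^1$ curves with $\Phi_{\theta_0}(\widehat U)=\Phi_\theta(U)$, then
$$\F_{\theta_0}(\widehat U,\widehat U')\le\F_\theta(U,U').$$
If $\theta>\theta_0$, the inequality is strict wherever $U\ne0$ and $(U/|U|)'\ne0$.
\end{itemize}}

We now prove Theorem B. Let $b>\sqrt3$ and $\theta_0=2/3$. For $\theta\in[\theta_0,1]$ and $y_0\in\R$, let $U=U_{\theta,y_0}$ be given by Theorem \ref{existence}, and put
$$\widehat U=\Phi_{\theta_0}^{-1}(\Phi_\theta(U)).$$
We denote by $\hat\psi,\hat\mu,\hat s$ the quantities of \ref{variables} for the curve $\widehat U$ and the parameter $\theta_0$. We continue to write $L_\theta$ for $L_\theta(U,U')$.

\subsection{A new parameter}
Suppose $\theta<1$, so that $L_\theta>0$. By Theorem \ref{contraction}, the function $m\mapsto\hat\psi'^2/m+\hat\mu m$ increases on $(\hat s,\infty)$ from the value $\F_{\theta_0}(\widehat U,\widehat U')\le L_\theta$ to infinity. Hence there is a unique positive $m(y)\ge\hat s(y)$ such that
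\begin{equation}\label{newtime}
\frac{\hat\psi'^2}m+\hat\mu\,m=L_\theta,\qquad\text{namely}\quad m=\frac{L_\theta+\sqrt{L_\theta^2-4\hat\mu\hat\psi'^2}}{2\hat\mu}.
\end{equation}
For $\theta=1$ we have $L_\theta=0$ and $\widehat U=0$, and the last formula gives $m=0$. Thus $m=m_{\theta,y_0}(y)$ is continuous in $(\theta,y_0,y)$.

For $\theta=\theta_0$ we have $\widehat U=U$. By \eqref{Lform}, $m=1$ where $s\le1$, while $m\ge s>1$ elsewhere. Therefore
$$g(\theta,y_0)=\int_{y_0}^{y_0+\pi b}m_{\theta,y_0}\,dy-\pi\sqrt3$$
is positive for $\theta=\theta_0$ and negative for $\theta=1$. Recall that $U_{\theta,y_0+\pi b}=U_{\theta,y_0}$. Lemma \ref{degree} provides $\theta\in(\theta_0,1)$ and $y_0$ such that $\int_Im\,dy=\pi\sqrt3$ for both intervals
$$I=[y_0,y_0+\pi b]\qquad\text{and}\qquad I=[y_0+\pi b,y_0+2\pi b].$$

\subsection{Conclusion}
On each of these intervals we reparametrize $\widehat U$ by $d\hat y=m\,dy$. We obtain a $C^1$ curve with opposite endpoints, defined on an interval of length $\pi\sqrt3$. In the new parameter its speed $s$ is $\hat s/m\le1$. By \eqref{Lform} and \eqref{newtime}, its action for the parameter $\theta_0$ is
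$$\int\Big(\frac{\hat\psi'^2}{m^2}+\hat\mu\Big)d\hat y=\int_IL_\theta\,dy.$$
Theorem \ref{arc}, with $\sqrt3$ in place of $b$, shows that this is at least $\pi/\sqrt3$. Hence $\W(F)\ge4\pi^2/\sqrt3$ by Theorem \ref{energy}.

Suppose that equality holds. Then $\sigma\ge r$ along $U$, so $\widehat U$ does not vanish identically on $I$. By Theorem \ref{arc}, the reparametrized curve is a half circle centred at the origin, with $\hat s/m=1$. Thus \eqref{newtime} gives $L_\theta=\F_{\theta_0}(\widehat U,\widehat U')$ on $I$. Since $\theta>\theta_0$ and $U/|U|=\widehat U/|\widehat U|$ has nonzero derivative, this contradicts Theorem \ref{contraction}. \qed

\section{Proof of Theorem C}\label{proofC}

Write $\mathsf K=\mathsf K(k)=\pi b/4$ and $J=2\mathsf E(k)-(1-k^2)\mathsf K$. The proof of the following lemma is a convexity argument of the type used by Brezis and Oswald \cite{BO}.

\subsection{Lemma}\label{pendulum}
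\textit{If $\chi\in C^1([0,\mathsf K])$ satisfies $\chi(0)=0$ and $|\chi|\le\pi/2$, then}
$$\int_0^{\mathsf K}(\chi'^2+\cos^2\chi)\,dy\ge J.$$

\begin{proof}
Let $\chi_0=\arcsin(k\operatorname{sn}(y,k))$. Then $\chi_0'=k\operatorname{cn}$ and $\cos\chi_0=\operatorname{dn}$, so the integral equals $J$ for $\chi=\chi_0$. The function $\chi_0$ is positive on $(0,\mathsf K]$ and satisfies
$$\chi_0''+w\chi_0=0,\qquad\chi_0(0)=\chi_0'(\mathsf K)=0,\qquad\text{where}\quad w=\frac{\sin2\chi_0}{2\chi_0}.$$
Integration by parts gives
$$\int_0^{\mathsf K}(\chi'^2-w\chi^2)\,dy=\int_0^{\mathsf K}\Big(\chi'-\frac{\chi_0'}{\chi_0}\chi\Big)^2dy\ge0,$$
with equality for $\chi_0$. The function $t\mapsto\cos^2\sqrt t$ is convex on $[0,\pi^2/4]$, so
$$\cos^2\chi\ge\cos^2\chi_0-w(\chi^2-\chi_0^2).$$
Integrating this and adding the previous inequality proves the lemma.
\end{proof}

For the curve $U_{\theta,y_0}$, let $z=1-2\theta r^2/D$ and $g(\theta,y_0)=\int_{y_0}^{y_0+\pi b}z\,dy$. We have $z\ge1/2$ when $\theta=1/4$, and $z=-1$ when $\theta=1$. By Lemma \ref{degree} we can choose $\theta\in(1/4,1)$ and $y_0$ so that $z$ has mean zero on both $[y_0,y_0+\pi b]$ and $[y_0+\pi b,y_0+2\pi b]$.

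Let $I$ be one of these intervals. Since $z=\cos2\psi$ and $\mu\ge\theta\mu=(1-z^2)/4$, formula \eqref{Lform} gives
$$4\int_IL_\theta\,dy\ge\int_I\Big(\frac{z'^2}{1-z^2}+1-z^2\Big)dy.$$
The function $z$ has equal values at the ends of $I$, so we can regard $z|_I$ as a Lipschitz function on a circle of length $\pi b=4\mathsf K$. It has a primitive $Z$ on this circle. By the intermediate value theorem, $Z$ takes the same value at some pair of opposite points. After adding a constant, $Z$ vanishes at both of them.

Put $h=\tanh Z$ and $\chi=\arcsin h$, so that $h'=(1-h^2)z$ and $\chi'=\sqrt{1-h^2}\,z$. We use the inequality
$$\frac{z'^2}{1-z^2}\ge-2hz'-(1-z^2)h^2$$
and integrate by parts around the circle. The result is
$$4\int_IL_\theta\,dy\ge\int\big(2h'z+(1-z^2)(1-h^2)\big)\,dy=\int(\chi'^2+\cos^2\chi)\,dy.$$
The circle is the union of four arcs of length $\mathsf K$, and $\chi$ vanishes at one end of each. By Lemma \ref{pendulum}, $\int_IL_\theta\,dy\ge J$. Adding the two intervals and using Theorem \ref{energy}, we get $\W(F)\ge4\pi J$. \qed

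\part*{Part II. Technical work}

\section{Construction of the centre curves}\label{construction}

In this section we prove Theorem \ref{existence}.

\subsection{Convex functions}
We regard $\mathbb B$ as the Klein model of hyperbolic space, with metric $g_{\mathbb B}$ and distance $d$. Thus $\cosh^2d(v,0)=1/(1-|v|^2)$, and conformal transformations of $S^n$ are the boundary values of isometries of $\mathbb B$. For $p\in S^n$, the Busemann function
$$\beta_p(v)=\log\frac{1-v\cdot p}{\sqrt{1-|v|^2}}$$
has unit gradient and Hessian $g_{\mathbb B}-d\beta_p\otimes d\beta_p$. Let
$$B_y(v)=\E\,\beta_{F(\cdot,y)}(v).$$

The closed curve $F(\cdot,y)$ is immersed, so it passes through each point only finitely many times. Consequently the Hessian of $B_y$ is positive definite, and the slope of $B_y$ along every geodesic ray tends to $1$. In particular $B_y(v)\to\infty$ as $|v|\to1$. If $F$ is replaced by $\varphi\circ F$, then $B_y$ is replaced by $B_y\circ\varphi^{-1}$ plus a constant.

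For $\theta\in(0,1]$ and $t\ge0$ define
$$\Psi_\theta(t)=-\tfrac12\log\big(1-(1-\theta)\cosh^2t\big),$$
with the value $+\infty$ where the argument of the logarithm is not positive. This function is nonnegative, nondecreasing and convex.

\subsection{Choice of $\varphi$}
Consider on $\mathbb B\times\mathbb B$ the function
$$G(v_1,v_2)=B_{y_0}(v_1)+B_{y_0+\pi b}(v_2)+2\Psi_\theta\big(d(v_1,v_2)/2\big).$$
The distance is convex on $\mathbb B\times\mathbb B$, and $\cosh^2(d/2)$ is smooth. Hence $G$ is smooth with positive definite Hessian on the convex open set where it is finite, and its sublevel sets are compact. It therefore has a unique critical point $(v_1,v_2)$, which is its minimum. By the implicit function theorem this point depends smoothly on $(\theta,y_0)\in(0,1]\times\R$.

Let $\varphi$ be the hyperbolic translation that moves the midpoint of $v_1$ and $v_2$ to the origin along the geodesic joining them. It depends smoothly on $(\theta,y_0)$. Replacing $y_0$ by $y_0+\pi b$ exchanges $v_1$ and $v_2$, and so leaves $\varphi$ unchanged. From now on we replace $F$ by $\varphi\circ F$, so that $v_2=-v_1$.

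\subsection{The curve}
For each $y$, the function
\begin{equation}\label{barycenter}
B_y(v)+\Psi_\theta(d(v,0))=\E\log(1-v\cdot F)-\tfrac12\log(\theta-|v|^2)
\end{equation}
has, for the same reasons, a unique critical point $v(y)$ in $\{|v|^2<\theta\}$. This point is a nondegenerate minimum. Hence it depends smoothly on $(\theta,y_0,y)$, and it has period $2\pi b$ in $y$.

With $\ell=1-v\cdot F$, the critical point equation reads
$$\E(F/\ell)=\frac v{\theta-|v|^2}.$$
It implies $\E(1/\ell)=1+v\cdot\E(F/\ell)=\theta/(\theta-|v|^2)$. So $U=v/\theta$ equals $\E(F/\ell)/\E(1/\ell)$. Being a weighted mean of unit vectors that are not all equal, $U$ lies in $\mathbb B$. Thus $U$ is a $\theta$-centre curve.

It remains to check that $U(y_0+\pi b)=-U(y_0)$. By the triangle inequality and the properties of $\Psi_\theta$, every $v\in\mathbb B$ satisfies
$$B_{y_0}(v)+\Psi_\theta(d(v,0))+B_{y_0+\pi b}(v_2)+\Psi_\theta(d(0,v_2))\ge G(v,v_2)\ge G(v_1,v_2).$$
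Equality holds for $v=v_1$. Hence $v_1$ minimizes \eqref{barycenter} for $y=y_0$, that is, $v(y_0)=v_1$. In the same way $v(y_0+\pi b)=v_2=-v_1$. \qed

\section{Two lemmas on periodic functions}\label{elementary}

\subsection{Proof of Lemma \ref{variance}}
Let $p$ be the primitive of $q-\overline q$ with mean zero. It has equal end values, so Wirtinger's inequality gives $\overline{p^2}\le(b^2/4)\Var q$. We have
$$q(1-\lambda q)=\overline q(1-\lambda\overline q)+(1-2\lambda\overline q)\,p'-\lambda p'^2,$$
and $p^2p'$ has mean zero. Hence
$$\overline{p^2q(1-\lambda q)}\le\overline q(1-\lambda\overline q)\,\overline{p^2}\le\frac{b^2}4\,\overline q(1-\lambda\overline q)\Var q.$$
Integration by parts and the Cauchy--Schwarz inequality give
$$(\Var q)^2=\big(\overline{p\,q'}\big)^2\le\overline{p^2q(1-\lambda q)}\;\;\overline{\Big(\frac{q'^2}{q(1-\lambda q)}\Big)}.$$
The inequality of the lemma follows.

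Suppose that $\lambda=0$, that $q$ is not constant, and that equality holds. Equality in Wirtinger's inequality gives $q'=p''=-4p/b^2$, with $p$ a nonzero sinusoid. Equality in the Cauchy--Schwarz inequality makes $q'$ a constant multiple of $pq$. Together these force $q$ to be constant, a contradiction. \qed

\subsection{Proof of Lemma \ref{degree}}
Write $g^*(\theta,y)=g(\theta,y+\pi b)$, and suppose that $g$ and $g^*$ have no common zero. Then $\zeta=(g+g^*)+i(g-g^*)$ has a continuous argument $\alpha$ on $[\theta_1,\theta_2]\times\R$. We can assume that $|\alpha(\theta_1,\cdot)|<\pi/2$.

Translation by $\pi b$ changes $\zeta$ into its complex conjugate. So the continuous function $\alpha(\theta,y)+\alpha(\theta,y+\pi b)$ takes values in $2\pi\Z$. It vanishes for $\theta=\theta_1$, and hence everywhere. By the intermediate value theorem $\alpha(\theta_2,\cdot)$ has a zero. This is impossible, since $\operatorname{Re}\zeta<0$ for $\theta=\theta_2$.

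So a common zero exists, and by the sign conditions it has $\theta_1<\theta<\theta_2$. \qed

\section{Monotonicity in $\theta$}\label{monotone}

In this section we prove Theorem \ref{contraction}.

At a point where $U=0$ we have $\psi'=0$, $\mu=1-\theta$ and $s=|U'|$. Elsewhere write $U=\tau u$, with $\tau=|U|=\tanh\rho$. Since $r=1/\cosh\rho$,
\begin{equation}\label{polar}
s^2=\rho'^2+\frac{\tau^2}{1-\tau^2}|u'|^2,\qquad\psi'^2=\theta\tau^2\mu\,\rho'^2.
\end{equation}

\subsection{Proof of (i)}
In both cases $\psi'^2\le\mu s^2$. If $s\ge1$, then $L_\theta=s\F_\theta\ge\F_\theta$. If $0<s<1$, then
$$L_\theta-\F_\theta=(1-s)\Big(\mu-\frac{\psi'^2}s\Big)\ge0.$$
The case $s=0$ is trivial.

\subsection{Proof of (ii)}
We fix the curve $\Phi_\theta(U)$ and show that $\F_\theta$ is nondecreasing in $\theta$. At a point where $U=0$ we have $\F_\theta=|\Phi_\theta(U)'|$, which does not depend on $\theta$.

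At other points $\Phi_\theta(U)=fu$, where $f=(1-\theta)\tau/D$. The quantities $f$, $f'$ and $u'$ are fixed, while $\tau>f$ is a strictly increasing function of $\theta$. From the definition of $f$ we obtain
$$D=\frac{1-\tau^2}{1-f\tau},\qquad\mu=\frac{f(1-f\tau)}\tau,\qquad f'=j\mu\rho',$$
where
$$j=1+\theta\tau^2=2-D=\frac{1-2f\tau+\tau^2}{1-f\tau}.$$
Put $\gamma=\mu^2\tau^2|u'|^2/(1-\tau^2)$. If $u'=0$, then $\F_\theta=|f'|$ does not depend on $\theta$. If $u'\ne0$, then $\gamma>0$ and \eqref{polar} gives
$$\F_\theta=\frac{f'^2+j\gamma}{\sqrt{f'^2+j^2\gamma}}.$$
Differentiating with respect to $\tau$,
$$\partial_\tau\F_\theta=\frac{f'^2\,\partial_\tau\big(j(2-j)\gamma\big)+j^3\gamma\,\partial_\tau\gamma}{2(f'^2+j^2\gamma)^{3/2}}.$$
On the other hand,
$$\gamma=f^2|u'|^2\Big(1-f^2+\frac{(\tau-f)^2}{1-\tau^2}\Big),\qquad j(2-j)\gamma=f^2|u'|^2\big(1-f^2+(\tau-f)^2\big).$$
Both expressions have positive derivative in $\tau$ for $f<\tau<1$. Hence $\partial_\tau\F_\theta>0$, and the proof is complete. \qed

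\end{document}
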